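\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hM}{\widehat{M}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\spn}{span}

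\title{Resilience of the Rank of Square Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M_n$ be a uniformly random $n\times n$ matrix of signs. We prove that, with high probability, $M_n$ cannot be made singular by flipping $(1-\eps)n/2$ of its entries. This settles a conjecture of Vu from 2008; the best previous lower bound on the number of flips was of order $n/\log n$. The main step is a superexponential estimate: the probability that $M_n$ has corank one and that both of its kernel vectors are unstructured is at most $2^{n+o(n)}/\sqrt{n!}$. The proof gives the same bound for the probability that $\det M_n$ equals any given nonzero integer, where it is sharp.
\end{abstract}

\section{Introduction}

Let $M_{n,m}$ be an $n\times m$ matrix of independent uniform signs, and write $M_n=M_{n,n}$. Koml\'os \cite{Kom} proved that $M_n$ is nonsingular asymptotically almost surely (a.a.s.), and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that the singularity probability is exponentially small. After improvements in \cite{TV07,BVW}, Tikhomirov \cite{Tik} proved that it is $(1/2+o(1))^n$, and a recent preprint of Hu, Song and Wu \cite{HSW} gives the asymptotic formula $(2+o(1))n^22^{-n}$.

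This paper concerns the distance from a typical sign matrix to the nearest singular one.

\begin{definition}
The \emph{resilience} $\Res(M)$ of an $n\times m$ sign matrix $M$ is its Hamming distance from the set of $n\times m$ sign matrices of rank less than $n$.
\end{definition}

Two rows can always be made equal or opposite with at most $m/2$ flips, so $\Res(M)\le m/2$. Vu conjectured that a.a.s.\ $\Res(M_n)=(1/2+o(1))n$; see \cite[Conjecture 7.4]{Vu08} and \cite[Conjecture 11.5]{Vu21}. Ferber, Luh and McKinley \cite{FLM} proved a rectangular version: a.a.s.\ $\Res(M_{n,m})\ge(1-\eps)m/2$ when $m\ge n+n^{1-\eps/6}$. For square matrices, the only lower bound in the literature is $\Omega(n/\log n)$, which follows from a union bound (see \cite{FLM,ARW}). We prove the conjecture.

\begin{theorem}\label{thm:res}
For every $\eps>0$ and every $m\ge n$, a.a.s.\ $\Res(M_{n,m})\ge(1-\eps)m/2$. In particular, a.a.s.
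\[
\Res(M_n)=(1/2+o(1))n.
\]
\end{theorem}

The adversary chooses among roughly $n^{(1-\eps)n/2}$ matrices, so we need probability bounds of order $n^{-n/2}$. For a real vector $a$ and independent uniform signs $\epsilon_i$, let
\[
\rho(a):=\sup_x\Pr\Big[\sum_i\epsilon_ia_i=x\Big].
\]
Kernel vectors with $\rho(a)\ge\exp(-n^{o(1)})$ are ruled out in \cite{FLM}, even for square matrices. The extra columns are used there to rule out the remaining, ``unstructured'' vectors. Without them there is an obstacle: since $\rho(a)\ge2^{-n}$ for every $a$, a bound on $\rho$ gains at most a factor $2^{-n}$ when the last column is exposed. Our second theorem overcomes this.

\begin{theorem}\label{thm:super}
Each of the following events has probability at most $2^{n+o(n)}/\sqrt{n!}$.
\begin{enumerate}
\item[(a)] $M_n$ has rank $n-1$, and its left and right kernel vectors $u,v$ satisfy $\rho(u),\rho(v)\le\exp(-\log^{70}n)$.
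\item[(b)] $\det M_n=D$, where $D$ is a given nonzero integer. The bound is uniform in $D$.
\end{enumerate}
\end{theorem}

Only (a) is needed for resilience, but (b) comes from the same proof. It confirms the bound $n^{-(1/2+o(1))n}$ conjectured in \cite[Section 6]{Vu21}; as far as we know, the published bounds are only exponential. It is sharp up to the factor $2^{o(n)}$, because $\det M_n$ is a multiple of $2^{n-1}$, is a.a.s.\ nonzero, and has second moment $n!$. Part (a) also yields Vu's local resilience conjecture \cite[Conjecture 11.6]{Vu21}.

\begin{corollary}\label{cor:diag}
A.a.s.\ all $2^n$ matrices obtained by flipping some diagonal entries of $M_n$ are nonsingular.
\end{corollary}

Here is an outline of the proof of Theorem \ref{thm:super}. We pass to $0/1$ matrices, whose determinant has typical size about
\[
V_n:=2^{-n}\sqrt{n!}.
\]
Suppose that the event in question has probability $e^{-\Delta}$, and let $M$ be conditioned on it. Delete a small fraction of the rows of $M$, and take a reduced basis of the integer kernel of the remaining rows. Each column index gives a vector, the list of the corresponding coordinates of the basis vectors, and this vector lies in a box with about $V_n$ integer points. We estimate the joint entropy of many such vectors in two ways.

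First, the entropy is nearly as large as the box allows. A pigeonhole argument over the size of the matrix finds a stage at which a random sum of these vectors has hardly more entropy than one of them. The random sum then has small doubling, so adding $O(\log n)$ dilates of it barely increases its entropy. But this sum of dilates nearly fills the box.

Second, the entropy is noticeably smaller if $\Delta<\log V_n-\Omega(n)$. Resample a block of the deleted rows while staying inside the event. This reveals at most $\Delta$ units of information, and it produces a determinantal equation that only a proportion of about $1/V_n$ of the configurations satisfy. We obtain a new equation for every batch of polylogarithmically many columns, and the savings add up.

Several ingredients come from earlier work. The structured kernel vectors are handled by the lemmas of \cite{FLM}, which rest on \cite{FJLS}, and the final union bound also follows \cite{FLM}. We use the entropic sumset inequalities of \cite{KV,Tao,GMT,GGMT} and the logarithmic cost of dilation, which goes back to Bukh \cite{Bukh}. Conditioning on some variables to make the others nearly independent is the pinning idea of \cite{Mon,RT}. Our count of integer matrices is in the spirit of \cite{Sch,Kat}, and our height estimate is related to the work of Nguyen and Wood \cite{NW} on cokernels of rectangular matrices.

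Section \ref{sec:aux} collects the auxiliary results, three of which are proved in the appendices. We prove Theorem \ref{thm:super} in Section \ref{sec:super}, and deduce Theorem \ref{thm:res} and Corollary \ref{cor:diag} in Section \ref{sec:res}.

\section{Auxiliary results}\label{sec:aux}

Logarithms are natural, $|x|$ is the Euclidean norm, and $n$ is large. We fix the parameters
\begin{equation}\label{eq:par}
t=\lceil\log^5n\rceil,\qquad L=\lceil n/t^2\rceil,\qquad j=\lceil n/t^4\rceil,\qquad h=\lceil n/t^6\rceil,\qquad k=3h.
\end{equation}
Note that $hn=O(jL)$ and $jn=O(L^2)$. An event holds \emph{with overwhelming probability} if it fails with probability $\exp(-\Omega(n\log^2n))$. This is preserved by union bounds over $n^{O(n)}$ events, and by conditioning on an event of probability at least $n^{-n}$. We often use Odlyzko's observation \cite{Odl} that an affine subspace of dimension $r$, over any field, contains at most $2^r$ vectors with entries in $\{0,1\}$.

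\subsection{Structured kernel vectors}

For a vector over $\F_p$, define $\rho_{\F_p}$ in the same way as $\rho$. A primitive integer vector $a$ is nonzero modulo $p$ and satisfies $\rho(a)\le\rho_{\F_p}(a)$. The following is the case $m'=n$ of Lemmas 3.3 and 3.4 of \cite{FLM}, combined with Lemma 2.6 there (in the numbering of the arXiv version).

\begin{theorem}[Ferber, Luh and McKinley]\label{thm:FLM}
Fix $0<\eps<1/100$ and a prime $p=\Theta(2^{n^{\eps/3}})$. Call a nonzero $a\in\F_p^n$ \emph{reachable} if $a^TM'=0$ over $\F_p$ for some sign matrix $M'$ differing from $M_n$ in at most $(1-\eps)n/2$ entries.
\begin{enumerate}
\item[(i)] With probability $1-2^{-\Omega(n)}$, every reachable vector has at least $n^{1-\eps/2}$ nonzero coordinates.
\item[(ii)] With probability $1-2^{-\Omega(n\log n)}$, every reachable vector $a$ with at least $n^{1-\eps/2}$ nonzero coordinates satisfies $\rho_{\F_p}(a)\le n/p$.
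\end{enumerate}
\end{theorem}

We also need to know that a random part of an unstructured vector is unstructured.

\begin{lemma}\label{lem:restrict}
If $a\in\R^n$ and $\rho(a)\le e^{-t^{13}}$, then $\rho(a_I)\le e^{-t^6}$ for all but a $1/t$ fraction of the $k$-element sets $I\subseteq[n]$.
\end{lemma}
\begin{proof}
Suppose that more than a $1/t$ fraction of the sets are exceptional. Let $U\subseteq[n]$ with $|U|\ge t^8$. By Chebyshev's inequality, a random $I$ satisfies $|I\cap U|\ge k|U|/2n$ with probability at least $1-1/t$, so some exceptional set does. We can therefore greedily cover all but $t^8$ coordinates by at most $t^6\log n$ exceptional sets. Since $\rho(a_{I\cup I'})\ge\rho(a_I)\rho(a_{I'})$, this gives $\rho(a)\ge\exp(-t^{12}\log n-t^8)>e^{-t^{13}}$, a contradiction.
\end{proof}

\subsection{Entropy}

We write $\HH$ for entropy and $\II$ for mutual information. The \emph{deficiency} of a random vector $X\in\{0,1\}^m$ given $Y$ is $\dfc(X\mid Y):=m\log2-\HH(X\mid Y)$. It is nonnegative, obeys the chain rule, and increases with further conditioning. It is superadditive over disjoint sets of coordinates of $X$. If $S(Y)\subseteq\{0,1\}^m$ always has density at most $e^{-\lambda}$, then conditioning on whether $X\in S(Y)$ shows that
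\begin{equation}\label{eq:fano}
\Pr[X\in S(Y)]\le(\dfc(X\mid Y)+1)/\lambda.
\end{equation}

For finitely supported random variables in a vector space over $\Q$, the \emph{Ruzsa distance} is $\dd[X;Y]:=\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies of $X,Y$. It is nonnegative and symmetric, and satisfies the triangle inequality \cite{Tao}.

\begin{lemma}\label{lem:ent}
The following hold for such random variables.
\begin{enumerate}
\item[(i)] If $X,Y_1,\dots,Y_r$ are independent, then $\HH(X+\sum_iY_i)-\HH(X)\le\sum_i(\HH(X+Y_i)-\HH(X))$.
\item[(ii)] If $Z=X+Y$, where $X$ and $Y$ may be dependent, then
\[
\sum_z\Pr[Z=z]\,\dd[(X\mid Z=z);(Y\mid Z=z)]\le3\,\II(X;Y)+2\HH(Z)-\HH(X)-\HH(Y).
\]
\item[(iii)] For every integer $i\ge1$ we have $\dd[Y;2^iY]\le7i\,\dd[Y;Y]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the Kaimanovich--Vershik inequality \cite{KV}, and (ii) is the entropic Balog--Szemer\'edi--Gowers lemma; both appear in \cite[Appendix A]{GGMT}. For (iii), let $Y_0,Y_1,Y_2$ be independent copies of $Y$, and put $U_\pm=Y_1\pm Y_2$. Each of the pairs $(Y_0-U_+,U_-)$ and $(Y_0-U_-,U_+)$ determines $Y_0-2Y_1$, and together they determine $Y_0,Y_1,Y_2$. By submodularity,
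\[
\HH(Y_0-2Y_1)+3\HH(Y)\le\HH(Y_0-U_+)+\HH(Y_0-U_-)+\HH(U_+)+\HH(U_-).
\]
Each of the first three terms on the right is at most $\HH(Y_0-Y_1-Y_2)$, which is at most $\HH(Y)+2\dd[Y;Y]$ by (i). The last equals $\HH(Y)+\dd[Y;Y]$. This proves the case $i=1$. The general case follows from the triangle inequality, since $\dd[2X;2Y]=\dd[X;Y]$.
\end{proof}

\subsection{Lattices and a counting lemma}

We use the following standard facts about a Euclidean lattice $\Pi$ of rank $r$ with successive minima $\lambda_1\le\dots\le\lambda_r$; see \cite{Cas,Henk,Sch}.
\begin{enumerate}
\item[(L1)] We have $\prod_i\lambda_i\le r^r\covol\Pi$, and $\Pi$ has a basis whose lengths have product at most $r^{2r}\covol\Pi$. We call such a basis \emph{reduced}.
\item[(L2)] A translate of $\Pi$ has at most $2^{O(r)}\prod_i\max(1,q/\lambda_i)$ points in a ball of radius $q$.
\item[(L3)] Let $P$ be the parallelepiped spanned by $r$ independent vectors of $\Pi$. A translate of $\Pi$ has at most $\mathrm{vol}_r(K+P)/\covol\Pi$ points in a convex subset $K$ of its affine span. (Count separately in each coset of the sublattice generated by these vectors.)
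\item[(L4)] If $\Pi$ is a primitive sublattice of a lattice $\Gamma$, then $\covol(\Gamma^*\cap\Pi^\perp)=\covol\Pi/\covol\Gamma$.
\end{enumerate}

The next lemma, proved in Appendix \ref{app:count}, is the source of the saving $1/V_n$.

\begin{lemma}\label{lem:count}
Let $1\le q_1\le\dots\le q_t$ and $q=q_1\cdots q_t$. Among the integer $t\times t$ matrices $T$ whose $l$-th column has length at most $q_l$ for every $l$, each of the following conditions is satisfied by at most $q^{t-1}(t\log3q)^{O(t^2)}$ matrices.
\begin{enumerate}
\item[(a)] $T$ has rank $t-1$, and its primitive left and right kernel vectors $a,c$ satisfy $|a|\le\max_l|c_l|q_l$.
\item[(b)] $|\det T|$ equals a given nonzero number.
\end{enumerate}
\end{lemma}

\subsection{Heights of rectangular matrices}

Let $G$ be an integer matrix with $m$ rows, rank $m$ and singular values $\sigma_1\ge\dots\ge\sigma_m$. Let $g(G)$ be the index in $\Z^m$ of the lattice generated by its columns, which is the greatest common divisor of its maximal minors. The \emph{height} $\hgt(G)$ is the covolume of the lattice of integer vectors in the kernel of $G$. By (L4), it is also the covolume of the lattice of integer vectors in the row space, so
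\begin{equation}\label{eq:ht}
\hgt(G)=\sigma_1\cdots\sigma_m/g(G).
\end{equation}
For any matrix, put $\Phi(G):=\sum_i\log\max(1,\sigma_i)$. An integer matrix is \emph{primitive} if its columns are independent modulo every prime. In that case every integer vector in its column space is an integer combination of its columns.

The next two lemmas control the terms in \eqref{eq:ht}. They are proved in Appendix \ref{app:height}.

\begin{lemma}\label{lem:sv}
With overwhelming probability, a uniform $M\in\{0,1\}^{n\times n}$ satisfies $\Phi(M)\ge\log V_n-o(n)$ and has at most $2n^{0.9}$ singular values less than $1$.
\end{lemma}

\begin{lemma}\label{lem:height}
There is an absolute constant $C$ such that the following holds. Let $0.9n\le m,m'\le1.1n$ and $0\le t'\le t$, and suppose that $s:=m'+t'-m\ge t$. Let $w\in\{0,\pm1\}^{m\times t'}$ be a fixed primitive matrix, let $A\in\{0,1\}^{m\times m'}$ be uniform, and put $G=[A\mid w]$ and $\kappa=n^{t'}\exp(C\log^2n)$. With overwhelming probability, either $G$ has rank less than $m$, or
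\[
g(G)\le\exp\Big(\frac{Cn\log^4n}{s}\Big)\qquad\text{and}\qquad\prod_i\min(1,\kappa\sigma_i(G))\ge\exp\Big(-\frac{Cn\log^4n}{s}\Big).
\]
\end{lemma}

\section{Proof of Theorem \ref{thm:super}}\label{sec:super}

We prove the following version for $0/1$ matrices, and return to signs in Section \ref{sec:complete}.

\begin{theorem}\label{thm:01}
Let $\cF\subseteq\{0,1\}^{n\times n}$ be one of the following families:
\begin{enumerate}
\item[(a)] the matrices of rank $n-1$ whose primitive left and right kernel vectors $u,v$ satisfy $\rho(u)\le e^{-t^{13}}$ and $|u|\le|v|$;
\item[(b)] the matrices with a given nonzero determinant $D$.
\end{enumerate}
Write $|\cF|=2^{n^2}e^{-\Delta}$. Then $\Delta\ge\log V_n-o(n)$, uniformly in $D$.
\end{theorem}

We may assume that $\Delta\le n\log n$. Let $M$ be uniform on $\cF$. It has deficiency $\Delta$, and its law is invariant under permutations of the rows and of the columns. To avoid degenerate submatrices, we border $M$ with $h$ further rows and $h$ further columns of independent uniform $0/1$ entries, indexed by $\cX=\{n+1,\dots,n+h\}$. Call the resulting matrix $\hM$. Write $[b]^+=[b]\cup\cX$, and let $G_{a,b}$ be the submatrix of $\hM$ with rows $[a]$ and columns $[b]^+$.

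\begin{lemma}\label{lem:good}
With probability at least $1-e^{-\sqrt n}$, for all $n-2L\le a\le b\le n$ the matrix $G=G_{a,b}$ has rank $a$ and satisfies
\[
g(G)\le e^{t^7},\qquad\sigma_a(G)\ge e^{-t^7},\qquad\log\hgt(G)=\Phi(M)+O(L\log^2n),
\]
and the same holds with $\hM^T$ in place of $\hM$.
\end{lemma}
\begin{proof}
By Odlyzko's observation, a uniform $a\times b$ matrix has rank at most $a-r$ with probability at most $2^{n-r^2}$. So with overwhelming probability $M_{[a]\times[b]}$ has rank at least $a-n^{2/3}$. Each border column then raises the rank with probability at least $1/2$ until it equals $a$. Hence $G$ has rank $a$ with probability $1-e^{-\Omega(h)}$.

Lemma \ref{lem:height}, with $t'=0$ and $s\ge h$, gives the bounds on $g(G)$ and $\sigma_a(G)$. The matrix $G$ arises from $M$ by adding and deleting $O(L)$ rows and columns. By interlacing and Lemma \ref{lem:sv}, we have $\Phi(G)=\Phi(M)+O(L\log n)$, and $G$ has $O(L)$ singular values less than $1$. By Lemma \ref{lem:height} their product is at least $\exp(-O(L\log^2n))$. Now apply \eqref{eq:ht}.
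\end{proof}

Every random variable below takes at most $\exp(n^{O(1)})$ values. Altering it on an event of probability $O(e^{-\sqrt n})$ therefore changes its entropy by less than $n^{-10}$. We suppress such errors, and argue as if the conclusion of Lemma \ref{lem:good} always held.

\subsection{Windows}

A \emph{window} is a quadruple $(a,b,a',b')$ of integers in $[n-2L,n]$ with $\max(a,b)\le\min(a',b')$. Given a window, put $I=[a']^+\setminus[a]$ and $J=[b']^+\setminus[b]$, and define the random subspace
\[
R=R(a,b,a',b'):=\big\{(z_J,(\hM z)_I):z\in\Q^{[b']^+},\ G_{a,b'}z=0\big\}\subseteq\Q^J\times\Q^I.
\]
Here and below, vectors are padded with zeros when necessary. Let $f(a,b,a',b'):=\HH(R)$. We record four properties.

\medskip\noindent(W1) \emph{Increasing $a$ or $b$, or decreasing $a'$ or $b'$, replaces $R$ by a function of $R$.} Indeed, each such step forgets a coordinate, possibly after intersecting with the hyperplane on which that coordinate vanishes.

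\medskip\noindent(W2) \emph{The subspace $R$ determines, and is determined by, the subspace attached to $\hM^T$ and the window $(b,a,b',a')$.} Indeed,
\[
R^\perp=\big\{(-(\hM^Ty)_J,y_I):y\in\Q^{[a']^+},\ (\hM^Ty)_{[b]}=0\big\}.
\]

The matrix $C:=\hM_{[a']^+\times[b]}$ has rank $b$ by Lemma \ref{lem:good}, so the map from $\ker G_{a,b'}$ to $R$ is bijective. Each $x\in\Q^{[b']^+}$ thus defines a linear functional $\bar x$ on $R$, namely $z\mapsto x\cdot z$. The map $x\mapsto\bar x$ is linear, depends only on $\hM_{[a']^+\times[b']^+}$, and has the row space of $G_{a,b'}$ as its kernel. Considering the graph of a functional gives the next property.

\medskip\noindent(W3) \emph{The pair $(R,\bar e_b)$ carries the same information as $R(a,b-1,a',b')$. If $x$ is row $a'+1$ of $\hM$, restricted to $[b']^+$, then $(R,\bar x)$ carries the same information as $R(a,b,a'+1,b')$.}

\medskip\noindent(W4) \emph{All the functionals $\bar x$ with $x\in\{0,1\}^{[b']^+}$ lie in a set of size $\exp(O(nt^7))$ determined by $R$.}

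To see this, let $g=g(C^T)\le e^{t^7}$. Then $gx$ is an integer combination of the rows indexed by $[a']^+$ and the vectors $e_c$ with $c\in J$. Hence $g\bar x$ lies in the lattice generated by the coordinate functionals of $R$. These have norm at most $1$, and the lattice is dual to the lattice of integer points of $R$. The latter contains the image of the integer kernel of $G_{a,b'}$, so its covolume is at most $n^{O(n)}$. Next, if $z\in\ker G_{a,b'}$ has image $r\in R$, then $|Cz_{[b]}|\le3n|r|$, so $|z|\le4ne^{t^7}|r|$. Thus $g\bar x$ has norm at most $e^{3t^7}$. Property (W4) follows from (L3) on summing over $g$.

\subsection{A lower bound on the entropy}

Let $R_*:=R(n-k,n-j,n,n)$. In this subsection we prove the following estimate. The proof uses only the symmetry of $M$ and the bound $\Delta\le n\log n$, so each step applies equally to $M^T$.

\begin{lemma}\label{lem:lower}
$\HH(R_*)\ge j\,\E\Phi(M)-O(jL\log^3n)$.
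\end{lemma}

For fixed $a,a',b'$, define the increments
\[
\alpha(b):=f(a,b-1,a',b')-f(a,b,a',b'),\qquad\beta(b):=f(a,b,a'+1,b')-f(a,b,a',b').
\]
By (W3), $\alpha(b)=\HH(\bar e_b\mid R)$ and $\beta(b)=\HH(\bar x\mid R)$, where $x$ is row $a'+1$. By (W4), both are $O(nt^7)$. Permuting the first $b$ columns does not change $R$, so
\begin{equation}\label{eq:concave}
\alpha(b-1)=\HH(\bar e_{b-1}\mid R,\bar e_b)\le\HH(\bar e_{b-1}\mid R)=\alpha(b).
\end{equation}
The next lemma says, roughly, that $\beta\ge\alpha$, and that near equality forces $\beta$ to be almost $\E\Phi(M)$.

\begin{lemma}\label{lem:key}
Let $s=\lceil\sqrt n\rceil$. Suppose that $(a,b,a',b')$ and $(a,b-s,a',b')$ are windows and that $a'\le n-h$. Put
\[
\theta=\theta(b):=\beta(b)-\alpha(b-s+1)+3\big(\beta(b)-\beta(b-s)\big)+n^{4/5}.
\]
Then $\theta\ge0$ and $\beta(b)\ge\E\Phi(M)-O\big((\theta+L)\log^2n\big)$.
\end{lemma}
\begin{proof}
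Let $A=\hM_{[a']^+\times[b']^+}$, and let $x$ be row $a'+1$ restricted to $[b']^+$. The deficiencies of the rows of $M$, each given the preceding rows, sum to $\Delta$ and are nondecreasing by symmetry. Hence
\[
\dfc(x\mid A)\le\delta:=\Delta/h\le t^6\log n.
\]

\emph{Step 1: small doubling.} Let $c=b-s+1$ and $P=\{c,\dots,b\}$. Condition on $A$ and on the coordinates of $x$ outside $P$. By superadditivity and symmetry, the bit $x_c$ then has deficiency at most $\delta/s$. By Pinsker's inequality, we can couple $x$ with a vector $x'$ having the same conditional law so that
\[
\Pr[x'_c=x_c]\le\sqrt{2\delta/s}.
\]
Put $\xi=x'-x$, which is supported on $P$, and let
\[
Y=\bar x,\qquad Y'=\bar x',\qquad S=Y'-Y=\sum_{i\in P}\xi_i\bar e_i.
\]
Then $\HH(Y\mid R)=\HH(Y'\mid R)=\beta(b)$ and $\HH(\xi)\le s\log3$. By (W3),
\[
\II(Y;S\mid R)\le\II\big(Y;(\bar e_i)_{i\in P}\mid R\big)+\HH(\xi)\le\beta(b)-\beta(b-s)+s\log3.
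\]
When $\xi_c\ne0$, we can recover $\bar e_c$ from $S$, $\xi$ and the other $\bar e_i$. Using (W4) when $\xi_c=0$, we get
\[
\alpha(c)=\HH\big(\bar e_c\mid R,(\bar e_i)_{i\in P\setminus\{c\}}\big)\le\HH(S\mid R)+s\log3+\sqrt{2\delta/s}\cdot O(nt^7).
\]
The error terms are $n^{3/4+o(1)}$. Therefore
\[
3\,\II(Y;S\mid R)+\beta(b)-\HH(S\mid R)\le\theta.
\]
Apply Lemma \ref{lem:ent}(ii) to $Y'=Y+S$ for each value of $R$. The average Ruzsa distance between the laws of $Y$ and $S$ given $(R,Y')$ is at most $\theta$, and in particular $\theta\ge0$. By the triangle inequality, the law of $Y$ given $(R,Y')$ has average distance at most $2\theta$ from itself. Moreover,
\[
\II(Y;Y'\mid R)=\beta(b)-\HH(S\mid R)+\II(Y;S\mid R)\le\theta.
\]

Using fresh randomness, sample $U$ from the conditional law of $Y'$ given $(R,Y)$. Then $(R,Y,U)$ has the law of $(R,Y,Y')$, and $U$ is independent of $(A,x)$ given $(R,Y)$. Thus $\II(x;U\mid A)\le\II(Y;U\mid R)\le\theta$. Writing $\dd_{R,U}$ for the Ruzsa distance of the law of $Y$ given $(R,U)$ from itself, we have shown that
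\begin{equation}\label{eq:doubling}
\E\,\dd_{R,U}\le2\theta\qquad\text{and}\qquad\dfc(x\mid A,U)\le\delta+\theta.
\end{equation}

\emph{Step 2: a sum of dilates.} Let $\ell=\lceil2\log_2n\rceil$, let $x^{(0)},\dots,x^{(\ell-1)}$ be conditionally independent copies of $x$ given $(A,U)$, and put $y=\sum_i2^ix^{(i)}$. We estimate the entropy of $\bar y$ from both sides.

Fix the values of $R$ and $U$, and let $Y_0$ be a copy of $Y$ independent of everything else. Apply Lemma \ref{lem:ent}(i) given $A$, drop the conditioning on $A$, and use Lemma \ref{lem:ent}(iii):
\begin{align*}
\HH(\bar y\mid A)\le\HH(Y_0-\bar y\mid A)&\le\HH(Y)+\sum_i\big(\HH(Y_0-2^i\bar x^{(i)}\mid A)-\HH(Y)\big)\\
&\le\HH(Y)+\sum_i\dd[Y;2^iY]\le\HH(Y)+7\ell^2\dd_{R,U}.
\end{align*}
Averaging over $(R,U)$ gives
\begin{equation}\label{eq:dil}
\HH(\bar y\mid A,U)\le\beta(b)+14\ell^2\theta.
\end{equation}

Let $m=b'+h$. The vector $y\in[0,2^\ell)^m$ determines all the $x^{(i)}$, so \eqref{eq:doubling} gives $\HH(y\mid A,U)\ge\ell(m\log2-\delta-\theta)$. Given $A$ and $\bar y$, the vector $y$ lies in a translate of the lattice of integer points in the row space of $G=G_{a,b'}$. By the Cauchy--Binet formula, an $a$-dimensional section of the unit cube in $\R^m$ has volume at most $\binom ma^{1/2}=e^{O(L\log n)}$. Applying (L3) with the rows of $G$, we see that the number of possibilities for $y$ is at most
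\[
(2^\ell+n)^ae^{O(L\log n)}/\hgt(G)\le2^{\ell m}e^{O(L\log n)}/\hgt(G).
\]
By Lemma \ref{lem:good}, it follows that $\HH(\bar y\mid A,U)\ge\E\Phi(M)-O(L\log^2n)-\ell(\delta+\theta)$. Comparing with \eqref{eq:dil} completes the proof.
\end{proof}

We find a window with small $\theta$ by sliding along the diagonal.

\begin{proof}[Proof of Lemma \ref{lem:lower}]
As $\Phi(M)\le n\log n$, we may assume that $\HH(R_*)\le jn\log n$. For $n-h-L\le N\le n-h$, let $F(N)$ be the average of $f(a,b,N,N)$ over all $a,b$ with
\[
h<N-a\le2h,\qquad j-2h<N-b\le j-h.
\]
We denote this average by $\langle\cdot\rangle$. By (W1), $F(n-h)\le\HH(R_*)$. For $N<n-h$ we have $F(N+1)-F(N)=\gamma_N+\gamma_N'$, where
\begin{align*}
\gamma_N&=\langle f(a,b+1,N+1,N)-f(a,b,N,N)\rangle,\\
\gamma'_N&=\langle f(a+1,b+1,N+1,N+1)-f(a,b+1,N+1,N)\rangle.
\end{align*}
With $a'=b'=N$, the first quantity is $\gamma_N=\langle\beta(b+1)-\alpha(b+1)\rangle$. Since $b$ ranges over an interval of length $h$, shifting it by at most $s$ changes the average of $\alpha$ or $\beta$ by $O(snt^7/h)=n^{1/2+o(1)}$. Hence
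\[
\langle\theta(b+1)\rangle=\gamma_N+O(n^{4/5}),
\]
and Lemma \ref{lem:key} gives $\gamma_N\ge-O(n^{4/5})$. By (W2), the same argument applies to $\hM^T$ and the windows $(b+1,a+1,N,N+1)$, and gives $\gamma_N'\ge-O(n^{4/5})$.

These $2L$ numbers sum to at most $jn\log n$. So some $N$ satisfies $\gamma_N=O(jn\log n/L+n^{4/5})=O(L\log n)$. For this $N$, Lemma \ref{lem:key} yields
\[
\langle\alpha(b+1)\rangle=\langle\beta(b+1)\rangle-\gamma_N\ge\E\Phi(M)-O(L\log^3n).
\]
By \eqref{eq:concave}, $f(a,b,N,N)\ge\alpha(b+1)+\dots+\alpha(N)\ge(j-2h)\alpha(b+1)$. Therefore
\[
\HH(R_*)\ge F(n-h)\ge F(N)-O(Ln^{4/5})\ge(j-2h)\,\E\Phi(M)-O(jL\log^3n).
\]
Finally, $h\,\E\Phi(M)=O(jL\log n)$.
\end{proof}

\subsection{An upper bound on the entropy}

We now use the definition of $\cF$.

\begin{lemma}\label{lem:upper}
$\HH(R_*)\le j\,\E\Phi(M)+O(jL\log^2n)-\lfloor j/2t\rfloor\big(\log V_n-\Delta-o(n)\big)$.
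\end{lemma}
\begin{proof}
In this proof, let $I$ and $J$ consist of the last $k$ and the last $j$ elements of $[n]$, respectively. Let $G=G_{n-k,n}$, and let $z_1,\dots,z_d$ be a reduced basis of its integer kernel, chosen as a function of $G$. Here $d=k+h$. Put
\[
\pi(x)=(x\cdot z_1,\dots,x\cdot z_d),\qquad Q_i=\lceil2n|z_i|\rceil,\qquad\cB=\Z^d\cap\prod_i[-Q_i,Q_i].
\]
Then $\pi$ maps every $0/1$ vector into $\cB$. By Lemma \ref{lem:good},
\begin{equation}\label{eq:box}
\log|\cB|\le\Phi(M)+O(L\log^2n).
\end{equation}

The subspace $R_*$ is determined by the images under $\pi$ of the vectors $e_c$ with $c\in J\cup\cX$ and of the rows of $\hM$ indexed by $I\cup\cX$. We first reveal all these images except the $\pi(e_c)$ with $c\in J$, together with $Q_1,\dots,Q_d$, the integer $g(G)$ and the block $M_{I\times J}$. This has entropy $O(hn\log n)=O(jL\log n)$. We then reveal the $\pi(e_c)$ with $c\in J$ in order, each at a cost of at most $\E\log|\cB|$, grouping the last $t\lfloor j/2t\rfloor$ of them into batches of size $t$.

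Fix a batch $K$, and let $J_0$ be the set of earlier elements of $J$, so that $|J_0|\ge j/2$. Let $\cP$ be everything revealed before $K$, and let $Z$ be the $t\times d$ matrix with rows $\pi(e_c)$, $c\in K$. By \eqref{eq:box} and the chain rule, it suffices to show that
\begin{equation}\label{eq:batch}
\HH(Z\mid\cP)\le t\,\E\log|\cB|-\log V_n+\Delta+o(n).
\end{equation}

\emph{Step 1: resampling.} Let $W$ be the block of $M$ on $I\times(J_0\cup K)$. Choose $M'$ uniformly among the members of $\cF$ that agree with $M$ outside this block, and let $W'$ be its block. Then $M'$ is uniform on $\cF$. We give it the same border as $M$, so it has the same $G$ and $\pi$. The deficiency of $W$ given the other entries of $M$ is at most $\Delta$. Hence $\dfc(W'\mid\hM)\le\Delta$ and $\dfc(W\mid M')\le\Delta$. The first inequality gives $\II(Z;W'\mid\cP)\le\Delta$, that is,
\begin{equation}\label{eq:cost}
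\HH(Z\mid\cP)\le\HH(Z\mid\cP,W')+\Delta.
\end{equation}

Let $w=(M'-M)_{I\times K}$, padded with zero rows when necessary. It is determined by $(\cP,W')$. If $w$ has rank $t$, its least singular value is at least $n^{-t}$, because $\det(w^Tw)\ge1$ and $\|w\|\le n$. Define
\[
\Lambda=\{z\in\Z^n:M'z\in\spn w\},
\]
where $\spn w$ is the column space of $w$.

\begin{claim}\label{cl:generic}
With probability $1-O(\log n/t)$, the matrix $w$ is primitive, $[M'\mid w]$ has rank $n$, and $\Lambda$ has rank $t$ and covolume at least $V_ne^{-o(n)}$.
\end{claim}
\begin{proof}
The law of $(M,M')$ is invariant under permutations of the columns in $J_0\cup K$. By superadditivity, $\dfc(M_{I\times K}\mid M')\le2t\Delta/j\le2t^5\log n$. By \eqref{eq:fano}, the block $M_{I\times K}$ therefore avoids any set of density at most $e^{-t^6}$ determined by $M'$, except with probability $O(\log n/t)$.

If $w$ is not primitive, then its columns are dependent modulo some prime $p\le t^t$, since its minors are at most $t^t$ in absolute value. The blocks for which this happens have density at most $t^{t+1}2^{t-k}\le e^{-t^6}$. In case (b) the rank condition is automatic. In case (a), let $u$ be the left kernel vector of $M'$. By Lemma \ref{lem:restrict} and the symmetry of the rows, $\rho(u_I)\le e^{-t^6}$ with probability at least $1-1/t$. Then the blocks with $u^Tw=0$ have density at most $e^{-t^6}$, and for all other blocks $[M'\mid w]$ has rank $n$.

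Apply Lemma \ref{lem:sv} to $M'$, and apply Lemma \ref{lem:height} with $s=t'=t$, taking a union bound over the at most $3^{kt}\le e^n$ choices of $w$. Adding columns does not decrease singular values. So with overwhelming probability, if $w$ is primitive and $[M'\mid w]$ has rank $n$, then
\[
\log\hgt([M'\mid w])\ge\Phi(M')-2n^{0.9}\log\kappa-O(n\log^4n/t)\ge\log V_n-o(n).
\]
As $w$ is primitive, $(z,c)\mapsto z$ is a bijection from the integer kernel of $[M'\mid w]$ to $\Lambda$. On this kernel $|c|\le n^{t+1}|z|$, so the bijection changes the covolume by a factor of at most $n^{O(t^2)}$.
\end{proof}

Fix a value of $(\cP,W')$. We will show that at most $|\cB|^te^{o(n)}/V_n$ values of $Z$ occur together with this value and the event in Claim \ref{cl:generic}. Since $(\log n/t)\log V_n=o(n)$, this and \eqref{eq:cost} imply \eqref{eq:batch}.

\emph{Step 2: reduction to a $t\times t$ matrix.} Let $B$ be the $d\times d$ matrix whose rows are the images under $\pi$ of the bordered rows of $M'$ indexed by $I$, followed by the $\pi(e_c)$ with $c\in\cX$. All its rows lie in $\cB$, and
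\[
B=B_0+wZ,
\]
where $B_0$ is determined by $(\cP,W')$. Identify $y\in\Z^d$ with $\sum_iy_iz_i$. Then $\Lambda$ becomes
\[
\{y\in\Z^d:By\in\spn w\}=\{y\in\Z^d:B_0y\in\spn w\},
\]
which does not depend on $Z$. Give $\R^d$ the norm $\|y\|=(\sum_iQ_i^2y_i^2)^{1/2}$. It dominates $|\sum_iy_iz_i|$, so the covolume $q_0$ of $\Lambda$ in this norm is at least $V_ne^{-o(n)}$. Fix a reduced basis $y^{(1)},\dots,y^{(t)}$ of $\Lambda$ for this norm, in order of increasing length, and put $q_l=n^{t+1}\|y^{(l)}\|$. Then $q:=\prod_lq_l\le n^{O(t^2)}q_0$.

Define a $t\times t$ matrix $T$ with columns $T_l$ by $By^{(l)}=wT_l$. It has integer entries since $w$ is primitive. Also $|T_l|\le n^t|By^{(l)}|\le n^td\|y^{(l)}\|\le q_l$. We check that $T$ satisfies the corresponding condition of Lemma \ref{lem:count}.

In case (a), let $u,v$ be the primitive kernel vectors of $M'$. Then $v\in\Lambda$, the matrix $T$ has rank $t-1$, and its primitive right kernel vector $c$ lists the coordinates of $v$ in the basis $(y^{(l)})$. The integer vector $u^Tw$ is nonzero and satisfies $u^TwT=0$. So the primitive left kernel vector $a$ of $T$ obeys
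\[
|a|\le n|u|\le n|v|\le n\sum_l|c_l|\|y^{(l)}\|\le\max_l|c_l|q_l.
\]

In case (b), consider the square matrix whose rows are the $n$ bordered rows of $M'$ and the $e_c$ with $c\in\cX$. Its determinant is $D$. Extending $z_1,\dots,z_d$ to a basis of $\Z^{n+h}$ shows that $|D|=g(G)|\det B|$, so $|\det B|$ is known and nonzero. The map $B$ sends $\spn\Lambda$ to $\spn w$ with matrix $T$, and it induces the same map between the quotient spaces as $B_0$. Hence $|\det T|$ is a nonzero number that does not depend on $Z$.

\emph{Step 3: counting.} Since $wT_l=B_0y^{(l)}+wZy^{(l)}$, the matrix $T$ determines each row of $Z$ modulo the lattice $\Pi=\{x\in\Z^d:x\cdot y=0\text{ for all }y\in\Lambda\}$. The span of $\Pi$ consists of the vectors $B^T\eta$ with $\eta^Tw=0$. By Cramer's rule, the space of such $\eta$ is spanned by integer vectors of $\ell_1$-norm at most $(t+1)!\le n^t$.

Divide the $i$-th coordinate by $Q_i$ for each $i$. Then $\cB$ lies in $[-1,1]^d$, the lattice $\Pi$ contains $d-t$ independent vectors in $[-n^t,n^t]^d$, and $\covol\Pi=q_0/\prod_iQ_i$ by (L4). By (L3), each coset of $\Pi$ has at most $n^{O(td)}|\cB|/q_0$ points in $\cB$. This bound is at least $1$, so $\log3q\le n^2$. By Lemma \ref{lem:count}, the number of possible $Z$ is at most
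\[
n^{O(t^3)}q_0^{t-1}\cdot\big(n^{O(td)}|\cB|/q_0\big)^t=e^{o(n)}|\cB|^t/q_0\le e^{o(n)}|\cB|^t/V_n,
\]
because $t^2d\log n=O(n\log n/t^4)$. This proves \eqref{eq:batch}, and with it the lemma.
\end{proof}

\subsection{Completing the proof}\label{sec:complete}

Comparing Lemmas \ref{lem:lower} and \ref{lem:upper}, we obtain
\[
\log V_n-\Delta\le o(n)+O(tL\log^3n)=o(n).
\]
This proves Theorem \ref{thm:01}.

To deduce Theorem \ref{thm:super}, multiply the rows and columns of $M_n$ by signs so that its first row and column consist of ones. Write the remaining entries as $1-2N_{rc}$. Then $N$ is a uniform $0/1$ matrix of order $n-1$, and $|\det M_n|=2^{n-1}|\det N|$. Thus Theorem \ref{thm:super}(b) follows from Theorem \ref{thm:01}(b).

The two matrices have the same corank. The kernel vectors of $N$ arise from those of $M_n$ by changing signs and deleting the first coordinate, which at most doubles $\rho$. Since $t^{13}=O(\log^{65}n)$, the event in Theorem \ref{thm:super}(a) puts $N$ or $N^T$ in the family of Theorem \ref{thm:01}(a). This completes the proof. \qed

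\section{Proof of Theorem \ref{thm:res}}\label{sec:res}

We may assume that $\eps<1/100$. First let $m=n$. A.a.s.\ the matrix $M_n$ is nonsingular and the conclusions of Theorem \ref{thm:FLM} hold for both $M_n$ and $M_n^T$. Suppose that this is so and that $\Res(M_n)\le(1-\eps)n/2$. Let $M'$ be a nearest singular sign matrix. Undoing one flip makes it nonsingular, so it has rank $n-1$. By Theorem \ref{thm:FLM}, both of its kernel vectors satisfy $\rho\le n/p\le\exp(-\log^{70}n)$. Thus $M'$ satisfies the condition in Theorem \ref{thm:super}(a).

Flipping a fixed set of entries preserves the law of $M_n$. Hence the probability that such an $M'$ exists is at most
\[
\sum_{i\le(1-\eps)n/2}\binom{n^2}{i}\cdot\frac{2^{n+o(n)}}{\sqrt{n!}}\le e^{O(n)}n^{(1-\eps)n/2}\,n^{-n/2}=o(1).
\]
This proves the theorem for $m=n$.

If $n\le m<n+n^{1-\eps/6}$, apply the square case to the first $n$ columns, with $\eps/2$ in place of $\eps$. For larger $m$ the statement is the main theorem of \cite{FLM}. \qed

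\begin{proof}[Proof of Corollary \ref{cor:diag}]
Take $\eps=1/200$. Assume that $M_n$ is nonsingular and that Theorem \ref{thm:FLM}(i) holds for $M_n$ and $M_n^T$. A minimal set of diagonal flips causing singularity produces a matrix $M'$ of rank $n-1$. Each of its primitive kernel vectors has at least $n^{1-\eps/2}$ nonzero coordinates modulo $p$. Otherwise, undoing the flips outside its support modulo $p$ would contradict (i). For a fixed set of flips, Theorems \ref{thm:FLM}(ii) and \ref{thm:super}(a) show that $M'$ has these properties with probability $2^{-\Omega(n\log n)}$. A union bound over the $2^n$ sets finishes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ARW} E. Aigner-Horev, D. Rosenberg and R. Weiss. Resilience of Rademacher chaos of low degree. arXiv:2402.10504.
\bibitem{BVW} J. Bourgain, V. Vu and P. M. Wood. On the singularity probability of discrete random matrices. \emph{J. Funct. Anal.} 258, 2010.
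\bibitem{Bukh} B. Bukh. Sums of dilates. \emph{Combin. Probab. Comput.} 17, 2008.
\bibitem{Cas} J. W. S. Cassels. \emph{An Introduction to the Geometry of Numbers}. Springer, 1959.
\bibitem{FJLS} A. Ferber, V. Jain, K. Luh and W. Samotij. On the counting problem in inverse Littlewood--Offord theory. \emph{J. Lond. Math. Soc.} 103, 2021.
\bibitem{FLM} A. Ferber, K. Luh and G. McKinley. Resilience of the rank of random matrices. \emph{Combin. Probab. Comput.} 30, 2021. arXiv:1910.03619.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201, 2025.
\bibitem{GMT} B. Green, F. Manners and T. Tao. Sumsets and entropy revisited. arXiv:2306.13403.
\bibitem{Henk} M. Henk. Successive minima and lattice points. \emph{Rend. Circ. Mat. Palermo (2) Suppl.} 70, 2002.
\bibitem{HSW} X. Hu, Z. Song and X. Wu. Sharp singularity asymptotics for discrete random matrices. arXiv:2609.39463.
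\bibitem{KKS} J. Kahn, J. Koml\'os and E. Szemer\'edi. On the probability that a random $\pm1$-matrix is singular. \emph{J. Amer. Math. Soc.} 8, 1995.
\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11, 1983.
\bibitem{Kat} Y. R. Katznelson. Singular matrices and a uniform bound for congruence groups of $SL_n(\Z)$. \emph{Duke Math. J.} 69, 1993.
\bibitem{Kom} J. Koml\'os. On the determinant of $(0,1)$ matrices. \emph{Studia Sci. Math. Hungar.} 2, 1967.
\bibitem{Mon} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19, 2008.
\bibitem{NW} H. H. Nguyen and M. M. Wood. Random integral matrices: universality of surjectivity and the cokernel. \emph{Invent. Math.} 228, 2022.
\bibitem{Odl} A. M. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. \emph{J. Combin. Theory Ser. A} 47, 1988.
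\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{Proc. SODA}, 2012.
\bibitem{Sch} W. M. Schmidt. Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height. \emph{Duke Math. J.} 35, 1968.
\bibitem{Tao} T. Tao. Sumset and inverse sumset theory for Shannon entropy. \emph{Combin. Probab. Comput.} 19, 2010.
\bibitem{TV06} T. Tao and V. Vu. On random $\pm1$ matrices: singularity and determinant. \emph{Random Structures Algorithms} 28, 2006.
\bibitem{TV07} T. Tao and V. Vu. On the singularity probability of random Bernoulli matrices. \emph{J. Amer. Math. Soc.} 20, 2007.
\bibitem{Tik} K. Tikhomirov. Singularity of random Bernoulli matrices. \emph{Ann. of Math.} 191, 2020.
\bibitem{Vu08} V. Vu. Random discrete matrices. In \emph{Horizons of Combinatorics}, Springer, 2008.
\bibitem{Vu21} V. Vu. Recent progress in combinatorial random matrix theory. \emph{Probab. Surv.} 18, 2021.
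\end{thebibliography}

\appendix

\section{Proof of the counting lemma}\label{app:count}

\begin{proof}[Proof of Lemma \ref{lem:count}]
We write $\lesssim$ for inequalities that hold up to a factor $t^{O(t^2)}$. Let $\Pi$ be the lattice of integer points in the span of all columns of $T$ in case (a), and of the first $t-1$ columns in case (b). Its successive minima $1\le\lambda_1\le\dots\le\lambda_{t-1}$ satisfy $\lambda_i\le q_{i+1}$, because the first $i+1$ columns have rank at least $i$. At the cost of a factor $O(\log3q)^t$, we may fix each minimum up to a factor of $2$. From now on the $\lambda_i$ are the minima for one particular $T$ in the resulting class.

If independent vectors $m_1,\dots,m_{t-1}$ realize the minima of such a lattice, then the vectors $m_i+\sum_{l<i}r_{il}m_l$, with integers $0\le r_{il}\le\lambda_i/\lambda_l$, span the same hyperplane and have lengths $O(t\lambda_i)$. There are at least $\prod_{l<i}\lambda_i/\lambda_l$ such tuples for each lattice, while $\Z^t$ contains $\lesssim\prod_i\lambda_i^t$ tuples with these length bounds. So the number of lattices in the class is
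\[
\lesssim\prod_i\Big(\lambda_i^t\prod_{l<i}\frac{\lambda_l}{\lambda_i}\Big).
\]

Every column of $T$ lies in $\Pi$, except that in case (b) the last column lies in one of two translates of $\Pi$ determined by the other columns. By (L2) and $\lambda_i\le q_{i+1}$, the number of matrices in the class is
\[
\lesssim\prod_{i=1}^{t-1}\Big(\prod_{l=1}^t\max(\lambda_i,q_l)\prod_{l<i}\frac{\lambda_l}{\lambda_i}\Big)=q^{t-1}\prod_{i=1}^{t-1}\mu_i,\qquad\text{where }\mu_i:=\prod_{l\le i}\frac{\lambda_l}{\min(\lambda_i,q_l)}.
\]
If $\lambda_l\le q_l$ for all $l$, which is always true in case (b), then every $\mu_i\le1$ and we are done.

Otherwise we are in case (a). Let $r$ be the least index with $\lambda_r>q_r$, and put $\nu=q_r^{-1}\prod_{l<r}\lambda_l/q_l\le1$. For $i<r$ we have $\mu_i\le1$. For $i\ge r$, we have $\min(\lambda_i,q_l)=q_l$ when $l\le r$ and $\min(\lambda_i,q_l)\ge\lambda_{l-1}$ when $r<l\le i$, so $\mu_i\le\nu\lambda_i$. Since $\covol\Pi=|a|$, (L1) gives
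\[
\prod_i\mu_i\le\nu\prod_{i\ge r}\lambda_i=\frac{\lambda_1\cdots\lambda_{t-1}}{q_1\cdots q_r}\lesssim\frac{|a|}{q_1\cdots q_r}.
\]
The first $r$ columns are shorter than $\lambda_r$, so they are dependent and $c$ is supported on $[r]$. Cramer's rule and Hadamard's inequality give $|c_l|q_l\le q_1\cdots q_r$ for every $l$. Thus $|a|\le q_1\cdots q_r$ by hypothesis, and $\prod_i\mu_i\lesssim1$.
\end{proof}

\section{Proofs of the height estimates}\label{app:height}

\begin{proof}[Proof of Lemma \ref{lem:sv}]
Let $x\in\{0,1\}^n$ be uniform, and let $E$ be a fixed subspace of codimension at least $d$. The function $\mathrm{dist}(x,E)$ is convex and $1$-Lipschitz, and has second moment at least $d/4$. As in \cite{TV06}, Talagrand's inequality gives absolute constants $C,c>0$ such that
\begin{equation}\label{eq:tal}
\Pr\big[\mathrm{dist}(x,E)\le\sqrt d/2-r\big]\le Ce^{-cr^2}\qquad(r\ge0).
\end{equation}

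Consider only the first $m=n-\lceil n^{0.9}\rceil$ rows. Call row $i$ \emph{short} if its distance from the span of the earlier rows is at most $\sqrt{n-i}/2-n^{0.35}$. By \eqref{eq:tal}, there are more than $\sqrt n$ short rows with probability at most $2^n\exp(-\Omega(n^{1.2}))$. Otherwise the other rows span a parallelepiped of volume at least $V_n\exp(-O(n^{0.9}\log n))$. This volume is at most $e^{\Phi(M)}$, which proves the first assertion.

For the second, repeatedly delete one of the $m$ rows that lies within distance $n^{0.4}$ of the span of the other remaining ones. Exposing the deleted rows in reverse order, we see from \eqref{eq:tal} that the process lasts $\lceil\sqrt n\rceil$ steps with probability at most $n^{\lceil\sqrt n\rceil}\exp(-\Omega(n^{1.4}))$. For a matrix with independent rows, $\sum_i\sigma_i^{-2}$ is the sum of the inverse squared distances of each row from the span of the others. So when the process stops, the remaining matrix has $\sum_i\sigma_i^{-2}\le n^{0.2}$. By interlacing, $M$ has at least $m-\sqrt n-n^{0.2}\ge n-2n^{0.9}$ singular values that are at least $1$.
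\end{proof}

For Lemma \ref{lem:height} we need to know that a dense subset of the cube nearly generates the integer lattice, and does so with small coefficients.

\begin{lemma}\label{lem:dense}
Let $\delta\ge1$ and $m\ge2$. Suppose that $\Sigma\subseteq\{0,\pm1\}^m$ spans $\R^m$ and contains at least $e^{-\delta}2^m$ points of $\{0,1\}^m$. Then there is a nonsingular $m\times m$ matrix $P$ such that each column of $P$ is an integer combination of elements of $\Sigma$ with coefficients of total absolute value $\exp(O(\log^2m))$, and
\[
|\det P|\le\exp(O(\delta\log^2m)),\qquad\prod_i\min(1,\sigma_i(P))\ge\exp(-O(\delta\log^2m)).
\]
\end{lemma}
\begin{proof}
Start with $U=[m]$, and do the following while $|U|>8\delta$. Fix the coordinates outside $U$ so that $\Sigma$ has density at least $e^{-\delta}>e^{-|U|/8}$ in the resulting copy of $\{0,1\}^U$. By the Sauer--Shelah lemma and Hoeffding's inequality, these points shatter a set $U'\subseteq U$ with $|U'|>|U|/4$. So for each $i\in U'$, some difference of two elements of $\Sigma$ equals $e_i$ plus a $\{0,\pm1\}$-vector supported on $U\setminus U'$. Replace $U$ by $U\setminus U'$.

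After $O(\log m)$ rounds we have $|U|\le8\delta$. Back substitution multiplies the total size of the coefficients by $O(m)$ in each round. It gives, for each $i\notin U$, a combination equal to $e_i$ plus a vector supported on the final set $U$. Complete these vectors to a basis of $\R^m$ with $|U|$ elements of $\Sigma$, and use them to clear the coordinates outside $U$ in the added elements.

The resulting matrix $P$ agrees with the identity outside the rows in $U$. So at most $8\delta$ of its singular values exceed $1$, and each is at most $\exp(O(\log^2m))$. As $|\det P|\ge1$, both bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:height}]
Let $r=\lfloor s/2\rfloor$ and $\delta=n\log^2n/r$, so that $\delta\log^2n=O(n\log^4n/s)$. Suppose that $G$ has rank $m$ and violates one of the two bounds. We will delete $r$ columns of $A$ one at a time, preserving the rank. Each deleted column will lie in a subset of $\{0,1\}^m$ of density less than $e^{-\delta}$. This subset will be determined by the matrix left after the deletion and by some side information, which has $n^{O(n)}$ possible values in total.

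Fix the side information and the sequence of deleted indices, and expose the deleted columns last, in reverse order. This bounds the probability of such an outcome by $n^{O(n)}e^{-\delta r}=\exp(-\Omega(n\log^2n))$, as required.

Deleting a column cannot decrease $g$ or increase a singular value, so a violation persists. It therefore suffices to describe one step, from a matrix $G'$ to a matrix $G''$. Note that the kernel of $G'$ always has dimension at least $t/2$.

\emph{The bound on $g$.} With overwhelming probability, for every prime $p\le n^n$ and every set $U$ of at most $n/2$ columns of $A$, the matrix $[A_U\mid w]$ has nullity less than $t/2$ modulo $p$. Indeed, the columns of $w$ are independent modulo $p$, and each further column lies in the span of the earlier ones with probability at most $2^{-n/3}$. So the failure probability is at most $n^{O(n)}2^{-nt/6}$. Assume that this property holds.

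For a column $i$ of $A$ present in $G'$, let $o_i$ be the greatest common divisor of the $i$-th coordinates of the integer kernel vectors of $G'$. If $o_i\ne0$, deleting this column preserves the rank and multiplies $g$ by $o_i$. The integer kernel is a primitive lattice, so its reduction modulo $p$ has dimension at least $t/2$. Hence each prime $p\le n^n$ fails to divide $o_i$ for more than $n/2$ of the at most $1.1n$ indices $i$. Since $1<g(G')\le n^n$, averaging gives an $i$ with $o_i\ne0$ such that the largest divisor of $g(G')$ coprime to $o_i$ is at least $g(G')^{1/3}$. Delete this column.

The deleted column lies in the lattice $\Gamma$ of those $y\in\Z^m$ for which $o_iy$ is an integer combination of the columns of $G''$. The index of $\Gamma$ is at least the largest divisor of $g(G'')$ coprime to $o_i$, hence at least $g(G)^{1/3}$. If $\Gamma$ had density at least $e^{-\delta}$ in $\{0,1\}^m$, then Lemma \ref{lem:dense} with $\Sigma=\Gamma\cap\{0,\pm1\}^m$ would bound this index by $\exp(O(\delta\log^2n))$. That is a contradiction when $C$ is large.

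The side information is the sequence of the $r$ chosen numbers $o_i$. Their product is at most $n^n$, so there are at most $n^{2n}\zeta(2)^r$ such sequences.

\emph{The bound on the singular values.} Let $(z,c)$ be a nonzero kernel vector of $G'$, where $c$ corresponds to the columns of $w$. All singular values of $w$ are at least $n^{-t'}$, so $|c|\le2n^{t'+1}|z|$. Delete the column for which $|z_i|$ is largest. This preserves the rank, and the deleted column lies in the ellipsoid $\mathcal E=\{G''y:|y|\le n^{t'+3}\}$.

Suppose that $\mathcal E$ had density at least $e^{-\delta}$ in $\{0,1\}^m$. For large $C$, Lemma \ref{lem:dense} with $\Sigma=\mathcal E\cap\{0,\pm1\}^m$ would give $P=G''\Xi$ with $\|\Xi\|\le\kappa$. Then $\kappa\sigma_i(G'')\ge\sigma_i(P)$ for all $i$, so
\[
\prod_i\min(1,\kappa\sigma_i(G''))\ge\exp(-O(\delta\log^2n)).
\]
This again is a contradiction when $C$ is large. No side information is needed in this case.
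\end{proof}

\end{document}
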